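\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title{Bounds on the number of automorphic forms\\ with a small Hecke field}
\author{Claude}
\date{Autonomous unpublished manuscript}
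\maketitle

\begin{abstract}
We bound the number of tame $\ell$-adic local systems on a curve over $\F_q$
whose Frobenius traces generate a number field of bounded degree. The bound is
exponential in the Euler characteristic and polylogarithmic in $q$. It proves
the function field form of Serre's conjecture on Hecke fields for all large
$q$. We attach to a set of local systems one determinant of traces, and compare
its size with its $\ell$-adic valuation. Over $\Q$ the same argument deduces
Serre's conjecture from the discriminant multiplicity conjecture, and proves it
for rational newforms of any weight and almost all levels.
\end{abstract}

\section{Introduction}

Serre showed in 1997 (see \cite{Se2}) that modular forms with a small field of
coefficients are rare. Fix an even weight $k\ge 2$, let $s(N)$ be the number of
newforms of weight $k$ on $\Gamma_0(N)$, and put
$$
s(N,d)=\#\{f \text{ newform of weight $k$ and level } N \,|\, [K_f:\Q]\le d\},
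$$
where $K_f$ is the Hecke field, generated by the coefficients of $f$. His
theorem gives $s(N,d)=o(s(N))$ when $d$ is fixed and $N$ runs through the
primes.

Murty and Sinha \cite{MS} made this effective, and other families are treated in
\cite{ST} and \cite{Bi}. The best general estimate known to us is due to Sarnak
and Zubrilina \cite{SZ}: for $k=2$, $N$ a large prime and $\beta<2/(d+2)$,
$$
s(N,d)\le \exp(-c(\log N)^{\beta})\,s(N),\qquad c=c(d,\beta)>0.
$$

The main open question is Serre's conjecture, which asks for a power saving. In
the formulation of \cite{SZ} it reads
$$
s(N,d)=O(s(N)^{\alpha})\qquad\text{for some } \alpha=\alpha(d)<1.
$$
For $k=2$ and $d=1$ one is counting elliptic curves, and the conjecture follows
from the work of Brumer and Silverman \cite{BS} (see also \cite{DK}). It is open
for $d\ge 2$.

The same question arises over the function field of a curve over $\F_q$. By the
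theorems of Drinfeld and Lafforgue \cite{Laf}, cusp forms then correspond to
irreducible $\ell$-adic local systems, and the Hecke field becomes the field of
Frobenius traces. The number of all local systems with given rank and
ramification typically grows as a power of $q$ (see \cite{Dr}, and \cite{FKM}
for general upper bounds). Computations of Kontsevich suggest that nearly all of
them have a trace field of very large degree. In this direction Lam \cite{Lam}
proved, for rank two systems with infinite monodromy at the cusps, that only
finitely many trace fields of given degree and unramified at the characteristic
occur. Litt \cite{Li} proved a finiteness theorem for a fixed curve and a fixed
$\ell$-adic field of coefficients. We know of no earlier power saving for the
number of systems of bounded degree.

In this paper we prove Serre's conjecture over function fields, with any
exponent $\alpha>0$, as soon as $q$ is large in terms of $d$ and $\alpha$. The
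bound behind it holds in every rank and on every curve. We do not prove the
conjecture for small $q$. Over $\Q$ we obtain a conditional result for every $d$
and an unconditional one for $d=1$.

The method is as follows. The estimates of \cite{Se2}, \cite{MS} and \cite{SZ}
come from the distribution of the Hecke eigenvalues on the real line. We use
instead that the eigenvalues are traces of representations. To $M$ local systems
we attach an $M\times M$ determinant of Frobenius traces. The Riemann hypothesis
over finite fields lets us choose it different from zero, and bounds its
absolute values.

On the other hand, a representation of a group with $b$ generators is a point of
an affine space of dimension $n^2b$, and every trace is a limit of polynomials
in that point. If the trace fields have small degree, these points fall into few
residue discs, for every $\ell$-adic embedding at once. The determinant is then
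highly divisible at all the places above $\ell$, and the product formula bounds
$M$.

This is the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic
form due to Heath-Brown \cite{HB}, applied to a space of representations.
Orthogonality of trace functions is used to count sheaves in \cite{FKM}, and the
size of a determinant of Fourier coefficients is used to bound congruences in
\cite{vK}. Over $\Q$ we also sort the representations by the fields cut out by
their reductions, as in the method of Faltings and Serre (see \cite{De2}).

We now state the results, in the order in which they are proved. Section 2
collects the facts on sheaves that we need, and \S 3 contains the determinant
lemma. All logarithms are in base $2$.

Let $X$ be a smooth geometrically connected curve over $\F_q$, of characteristic
$p$, with genus $g$ and with $s$ geometric points at infinity. Put
$$
b=2g+s+1.
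$$
We consider the tamely ramified irreducible lisse sheaves of rank $n$ on $X$
with determinant of finite order. Let $L_n(X,d)$ be the number of those whose
trace field has degree at most $d$, counted up to twist by characters of the
constant field. The main result is proved in \S 4:

\begin{theorem}\label{th1}
For every curve $X$ over $\F_q$ and all $n,d\ge 1$,
$$
L_n(X,d)\le
\Bigl(2500\,n^2d^2\,3^{nd}\,\Bigl(1+\frac{\log q}{b}\Bigr)\Bigr)^{n^2b}.
$$
\end{theorem}

For fixed $n$ and $d$ this is a power of $\log q$ when $b$ is fixed. When
$b\ge\log q$ it is at most $C^b$, with $C$ independent of $q$. Tameness is
automatic if $p>n^2d+1$ (see \ref{comp}).

For a cuspidal automorphic representation $\pi$, let $\Q(\pi)$ be the field
generated by its unramified Hecke eigenvalues.

\begin{corollary}\label{cor1}
Given $n$ and $\varepsilon>0$ there is $q_0$ such that the following holds for
$q\ge q_0$.
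\begin{enumerate}
\item[a)] $L_n(X,d)\le q^{\varepsilon b}$ for every $X$ and every
$d\le \varepsilon\log q/(2n^3)$.
\item[b)] Let $K$ be a function field of genus $g$ with constant field $\F_q$,
let $N$ be an effective divisor, and let $d\le\varepsilon\log q/(8n^3)$. Assume
that $N$ is squarefree or that $p>2n^2d+1$. Then at most
$$
q^{\varepsilon(2g+\deg N+1)}
$$
cuspidal representations $\pi$ of $\GL_n$ over $K$ have trivial central
character, conductor $N$ and $[\Q(\pi):\Q]\le d$.
\end{enumerate}
\end{corollary}

The exact analogue of Serre's setting is the following. For an irreducible
$N\in\F_q[T]$, let $s_q(N)$ be the number of newforms attached to the Drinfeld
modular curve $X_0(N)$, that is, its genus. Let $s_q(N,d)$ be the number of
those whose Hecke field has degree at most $d$.

\begin{corollary}\label{cor2}
Given $d$ and $\alpha>0$ there is $q_0$ such that
$$
s_q(N,d)\le s_q(N)^{\alpha}
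$$
for all $q\ge q_0$ and all irreducible $N\in \F_q[T]$ of degree at least $3$.
\end{corollary}

In \S 5 we show that, under the Riemann hypothesis for number fields, the
dependence on $d$ becomes polynomial:

\begin{theorem}\label{th2}
Assume the Riemann hypothesis for Dedekind zeta functions. There is $C=C(n)$
such that
$$
L_n(X,d)\le (d\log(2qb))^{Cb}.
$$
\end{theorem}

So, for fixed $b$ and large $q$, all but $q^{\varepsilon}$ of the systems have a
trace field whose degree is at least a positive power of $q$.

Section 6 returns to classical modular forms. Let $\nu_D(N)$ be the number of
subfields of $\Qb$ of degree at most $D$ which are unramified at the primes not
dividing $2N$. The discriminant multiplicity conjecture (see \cite{Du} and
\cite{PTW}) states that there are $O(|\Delta|^{\varepsilon})$ number fields of
fixed degree and discriminant $\Delta$, for every $\varepsilon>0$.

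\begin{theorem}\label{th3}
Fix $k$, $d$ and $\varepsilon>0$. There are $D$ and $\delta>0$ such that
$s(N,d)\le N^{\varepsilon}$ for every large $N$ with $\nu_D(N)\le N^{\delta}$.
In particular the discriminant multiplicity conjecture implies
$s(N,d)=O(N^{\varepsilon})$, and hence Serre's conjecture.
\end{theorem}

For rational newforms we need no hypothesis, provided that we discard a thin set
of levels. Recall that the number of all newforms of weight $k$ and level at
most $x$ has order $x^2$.

\begin{theorem}\label{th4}
Fix $k$ and $\varepsilon>0$. There is $\delta>0$ such that
$s(N,1)\le N^{\varepsilon}$ for all but $O(x^{1-\delta})$ levels $N\le x$.
Consequently, for some $\delta'=\delta'(k)>0$,
$$
\sum_{N\le x}s(N,1)=O(x^{2-\delta'}).
$$
\end{theorem}

\section{Notations and Preliminaries}

\subsection{Notations}

For a prime $\ell$, let $v$ be the valuation of $\Qb_\ell$ with $v(\ell)=1$, and
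$\Zb_\ell$ its valuation ring. A \emph{ring of type} $(e,f)$ is the ring of
integers of a finite extension of $\Q_\ell$ in $\Qb_\ell$ with ramification
index at most $e$ and residue degree at most $f$. Representations of profinite
groups are continuous, and generators are topological generators. We put
$$
r=n^2b.
$$

The geometric tame fundamental group of $X$ has $2g+s$ generators
(\cite{SGA1}, X.3.10 and XIII.2.12). Hence the arithmetic tame fundamental group
$\pi_1^t(X)$ has $b$ generators.

\subsection{Sheaves and their companions}

Fix a prime $\ell_0\ne p$ and embeddings of $\Qb$ in $\mathbb C$ and in
$\Qb_{\ell_0}$. From now on, a \emph{sheaf} is an irreducible lisse
$\Qb_{\ell_0}$-sheaf of rank $n$ on $X$ with determinant of finite order. For
$x\in X(\F_{q^m})$ let $t_V(x)$ be the trace of the Frobenius of $x$ on $V$. The
\emph{trace field} $E(V)$ is generated by all these numbers, for all $m$. Its
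degree will be called the degree of $V$.

Let $\alpha^{\deg}$ be the character of $\Gal(\Fb_q/\F_q)$ which takes the value
$\alpha$ on the Frobenius. Two sheaves are \emph{equivalent} if
$V'\cong V\otimes\alpha^{\deg}$ for some $\alpha$. Thus $L_n(X,d)$ is the number
of equivalence classes containing a tame sheaf of degree at most $d$.

We use the following theorem of Lafforgue (\cite{Laf}, Th\'eor\`eme VII.6).

\begin{theorem}\label{laf}
Let $V$ be a sheaf.
\begin{enumerate}
\item[a)] $E(V)$ is a number field.
\item[b)] Let $\alpha$ be an eigenvalue of the Frobenius of $x\in X(\F_{q^m})$.
Then all the complex conjugates of $\alpha$ have absolute value $1$, and
$q^{nm}\alpha$ is an algebraic integer.
\item[c)] For every prime $\ell\ne p$ and every embedding
$\sigma:E(V)\to\Qb_\ell$ there is an irreducible lisse $\Qb_\ell$-sheaf
$V_\sigma$ of rank $n$ with $t_{V_\sigma}=\sigma\circ t_V$. The sum
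$V_\sigma^{\oplus n}$ is defined over the closure $E_\sigma$ of $\sigma(E(V))$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{comp}
Let $V$ be a sheaf of degree at most $d$.
\begin{enumerate}
\item[a)] $V$ is tame if and only if $V_\sigma$ is tame.
\item[b)] $V_\sigma$ comes from a representation in $\GL_n(O)$, where $O$ is the
ring of integers of the unramified extension of degree $n$ of $E_\sigma$. This
ring has type $(d,nd)$, and it has type $(1,n)$ if $E_\sigma=\Q_\ell$.
\item[c)] If $p>n^2d+1$, then $V$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The $L$-functions of $V$ and $V_\sigma$ are rational functions which
correspond under $\sigma$. So they have the same degree, and the two sheaves
have the same Euler characteristic. By the Grothendieck--Ogg--Shafarevich
formula they have the same total Swan conductor.

b) The obstruction to defining $V_\sigma$ over $E_\sigma$ is a Brauer class of
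order dividing $n$. It is split by the unramified extension of degree $n$. By
compactness there is a stable lattice.

c) Take for $\ell$ a prime which is a primitive root modulo $p$. The ring $O$
has rank at most $nd$ over $\Z_\ell$, so the monodromy group of $V_\sigma$
embeds in $\GL_{n^2d}(\Z_\ell)$. Since $p$ does not divide $\ell^i-1$ for
$1\le i\le n^2d$, this group has no non-trivial pro-$p$ subgroup. Now apply a).
\end{proof}

\subsection{Orthogonality}

The numbers $\alpha$ with $V\otimes\alpha^{\deg}\cong V$ form a group. Taking
determinants we see that it is the group of $j$-th roots of unity for a divisor
$j=j(V)$ of $n$. Put
$$
\langle V,V'\rangle_m=\sum_{x\in X(\F_{q^m})}t_V(x)\,\overline{t_{V'}(x)}.
$$
The next lemma is a standard consequence of Deligne's work.

\begin{lemma}\label{orth}
Let $V,V'$ be tame sheaves.
\begin{enumerate}
\item[a)] If they are not equivalent, then
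$|\langle V,V'\rangle_m|\le r\,q^{m/2}$.
\item[b)] If $j(V)$ divides $m$, then
$\langle V,V\rangle_m\ge q^m-r\,q^{m/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W=V\otimes V'^{\vee}$. By \ref{laf} b) it is pure of weight $0$, and its
trace function is $t_V\overline{t_{V'}}$. We apply the trace formula to the
groups $H^i_c=H^i_c(X_{\Fb_q},W)$, of dimensions $h^i$. We have
$h^0,h^2\le n^2$, and $h^0=0$ if $s>0$. As $W$ is tame, its Euler characteristic
is $n^2(2-2g-s)$. Therefore
$$
h^0+h^1=n^2(2g-2+s)+2h^0+h^2\le n^2(2g+s+1)=r.
$$
By \cite{De1}, 3.3.1, the eigenvalues of Frobenius on $H^0_c$ and $H^1_c$ have
absolute value at most $q^{1/2}$. So these groups contribute at most $rq^{m/2}$.

The group $H^2_c$ is the space of geometric coinvariants of $W$, twisted by
$(-1)$. An eigenvalue $q\alpha$ on it gives a non-zero map
$V\to V'\otimes\alpha^{\deg}$, which is an isomorphism. In case a) it follows
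that $H^2_c=0$. In case b) we get $\alpha^m=1$ for every eigenvalue, and the
trace map $V\otimes V^{\vee}\to\Qb_{\ell_0}$ shows that $h^2\ge1$. So $H^2_c$
contributes $h^2q^m\ge q^m$.
\end{proof}

\section{The determinant lemma}

In this section $\Gamma$ is any profinite group with $b$ generators, $\ell$ is a
prime, and $r=n^2b$.

\begin{definition}
A \emph{trace polynomial} is a function of the representations $\rho$ of
$\Gamma$ of the form
$$
\Phi(\rho)=P(\tr\rho(g_1),\dots,\tr\rho(g_c)),
$$
where $P$ is a polynomial with integer coefficients and
$g_1,\dots,g_c\in\Gamma$.
\end{definition}

\subsection{The local estimate}

\begin{lemma}\label{local}
Let $\Phi_1,\dots,\Phi_M$ be trace polynomials and let $A$ be an $M\times M$
matrix over $\Zb_\ell$. Assume that $M'$ of its rows have the form
$$
(\Phi_1(\rho_i),\dots,\Phi_M(\rho_i)),\qquad \rho_i:\Gamma\to\GL_n(O_i),
$$
where each $O_i$ is a ring of type $(e,f)$. Then, for every integer $t\ge1$,
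$$
v(\det A)\ge\frac te\,(M'-h),\qquad\text{where }\
h=2\,\ell^{fr}\binom{t+r}{r}.
$$
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_b$ be generators of $\Gamma$. The words in the
$\gamma_i$ with non-negative exponents are dense in $\Gamma$, because they fill
every finite quotient. If we move the elements of $\Gamma$ occurring in the
$\Phi_j$, the $M'$ given rows vary continuously, and the inequality to be proved
is a closed condition. So we may assume that all these elements are such words.

Let $z_i\in O_i^{\,r}$ be the list of the entries of
$\rho_i(\gamma_1),\dots,\rho_i(\gamma_b)$. There are now polynomials
$F_j\in\Z[Z_1,\dots,Z_r]$, independent of $i$, with
$$
\Phi_j(\rho_i)=F_j(z_i).
$$
The reduction of $z_i$ lies in $\F_{\ell^a}^{\,r}$ for some $a\le f$, so it takes
at most $2\ell^{fr}$ values. Let $c_i\in O_i^{\,r}$ be the Teichm\"uller lift of
this reduction. The coordinates of $z_i-c_i$ have valuation at least $1/e$.

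Write the Taylor expansion $F_j(Y+Z)=\sum_\mu F_{j,\mu}(Y)Z^\mu$, where $\mu$
runs over the multi-indices and the $F_{j,\mu}$ have integer coefficients. The
row attached to $\rho_i$ is then $u_i+w_i$, where
$$
u_i=\sum_{|\mu|<t}(z_i-c_i)^\mu\,(F_{1,\mu}(c_i),\dots,F_{M,\mu}(c_i))
$$
is integral and the entries of $w_i$ have valuation at least $t/e$. There are at
most $\binom{t+r}{r}$ multi-indices with $|\mu|<t$, and at most $2\ell^{fr}$
different points $c_i$. Hence the vectors $u_i$ span a space of dimension at
most $h$.

Expand $\det A$ by linearity in these $M'$ rows. A term containing more than $h$
of the $u_i$ vanishes. Every other term contains at least $M'-h$ of the $w_i$,
and its remaining rows are integral.
\end{proof}

\subsection{The product formula}

Let $A=(a_{ij})$ be an $M\times M$ matrix whose entries are integers of a number
field $F$, and fix trace polynomials $\Phi_1,\dots,\Phi_M$. We say that an
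embedding $\sigma:F\to\Qb_\ell$ is \emph{good} for the row $i$ if there is a
representation $\rho:\Gamma\to\GL_n(O)$, with $O$ of type $(e,f)$, such that
$$
\sigma(a_{ij})=\Phi_j(\rho)\qquad\text{for all } j.
$$

\begin{proposition}\label{global}
Let $\kappa,\tau$ be positive integers and $M=(24\,\kappa\,\ell^f\tau)^r$.
Assume that $\det A\ne0$, that all the complex conjugates of the $a_{ij}$ have
absolute value at most $H$, and that for each row a proportion at least
$1/\kappa$ of the embeddings are good. Then
$$
\tau r\le\kappa e\,\log(MH^2).
$$
\end{proposition}

\begin{proof}
Take $t=\tau r$ in \ref{local}. Since $\binom{t+r}{r}\le(6\tau)^r$, we have
$$
h\le 2\,(6\ell^f\tau)^r=\frac{2M}{(4\kappa)^r}\le\frac M{2\kappa}.
$$
The number of rows for which $\sigma$ is good is at least $M/\kappa$ on average
over $\sigma$. The estimate of \ref{local} is linear in this number, so the
average of $v(\sigma(\det A))$ is at least $tM/(2\kappa e)$.

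The sum of these valuations is the valuation of the norm of $\det A$. This norm
is a non-zero integer. By Hadamard's inequality its absolute value is at most
$(\sqrt M H)^{M[F:\Q]}$. As $\ell\ge2$, we obtain
$$
\frac{tM}{2\kappa e}\le M\log(\sqrt M H),
$$
which is the statement.
\end{proof}

Note that the degree of $F$ does not appear in the conclusion. This allows us to
treat together sheaves whose trace fields are unrelated.

\section{Curves}

\subsection{A determinant of Frobenius traces}

Put $u=(\log q)/b$, and let $\ell\ne p$.

\begin{proposition}\label{key}
Let $\kappa,e,f,\tau$ be positive integers with $\kappa e\le d$, and put
$B=\kappa\ell^f$ and $M=(24B\tau)^r$. Let $V_1,\dots,V_M$ be pairwise
inequivalent tame sheaves. Assume that, for each $i$ and for a proportion at
least $1/\kappa$ of the embeddings $\sigma:E(V_i)\to\Qb_\ell$, the sheaf
$(V_i)_\sigma$ comes from a representation over a ring of type $(e,f)$. Then
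\begin{equation}\label{ineq}
\tau\le 2du+5nd\,\log(48B\tau).
\end{equation}
\end{proposition}

\begin{proof}
Let $m$ be the least positive multiple of $n$ with $q^m>(Mr)^2$. Then
$$
q^m\le q^n(Mr)^2.
$$
By \ref{orth}, the hermitian matrix $(q^{-m}\langle V_i,V_j\rangle_m)$ has
diagonal entries greater than $1-1/M$, and its other entries have absolute value
less than $1/M$. So it is invertible. Hence the functions $t_{V_i}$ are linearly
independent on $X(\F_{q^m})$, and there are points $x_1,\dots,x_M$ of this set
such that
$$
A=\bigl(q^{nm}\,t_{V_i}(x_j)\bigr)
$$
is invertible. By \ref{laf} b) its entries are algebraic integers whose
conjugates are bounded by $H=nq^{nm}$.

Take $\Gamma=\pi_1^t(X)$, let $F$ be the compositum of the $E(V_i)$, and let
$\Phi_j(\rho)=q^{nm}\tr\rho(\mathrm{Frob}_{x_j})$. The sheaves $(V_i)_\sigma$
are representations of $\Gamma$ by \ref{comp} a). Each embedding of $E(V_i)$ has
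the same number of extensions to $F$. So \ref{global} applies. Using $n^2\le r$,
we have
$$
MH^2\le Mn^2\,q^{2n^2}(Mr)^{4n}\le q^{2n^2}(Mr)^{5n}.
$$
Therefore
$$
\tau r\le d\,\bigl(2n^2\log q+5nr\log(24B\tau)+5n\log r\bigr).
$$
Divide by $r=n^2b$ and use $\log r\le r$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

Take $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. By \ref{comp} b), tame
sheaves of degree at most $d$ satisfy the hypothesis of \ref{key} with
$$
\kappa=1,\qquad e=d,\qquad f=nd.
$$
Then $B\le3^{nd}$ and $\log(48B)\le 7.2\,nd$. Choose
$$
\tau=\lceil100\,n^2d^2(1+u)\rceil.
$$
We have $\log\tau\le\sqrt\tau$ and $nd\le\sqrt\tau/10$. So the right hand side
of (\ref{ineq}) is at most
$$
2du+36\,n^2d^2+5nd\sqrt\tau\le0.36\,\tau+0.5\,\tau<\tau.
$$
Thus there cannot be $(24B\tau)^r$ inequivalent tame sheaves of degree at most
$d$. Since $\tau\le101\,n^2d^2(1+u)$, this proves \ref{th1}.

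\subsection{Proof of the corollaries}

If $d\le\varepsilon\log q/(2n^3)$, then $3^{n^3d}\le q^{0.8\,\varepsilon}$.
Moreover
$$
\bigl(2500\,n^2d^2(1+\log q)\bigr)^{n^2}\le q^{0.2\,\varepsilon}
$$
for $q$ large in terms of $n$ and $\varepsilon$. So \ref{cor1} a) follows from
\ref{th1}.

For b), let $X$ be the complement of the support of $N$ in the projective curve
of $K$. Then $b\le2g+\deg N+1$. The Langlands correspondence \cite{Laf} attaches
injectively to $\pi$ a sheaf $V$ on $X$ with trivial determinant and Artin
conductor $N$. Its Frobenius eigenvalues are the Satake parameters of $\pi$.
Hence $E(V)\subset\Q(\pi)(\sqrt q)$, and $V$ has degree at most $2d$.

The sheaf $V$ is tame. If $N$ is squarefree, this is because wild ramification
forces a conductor exponent of at least $2$. If $p>2n^2d+1$, it follows from
\ref{comp} c). An equivalence class contains at most $n$ sheaves with trivial
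determinant. So there are at most $nL_n(X,2d)$ representations $\pi$, and we
conclude by part a) with $\varepsilon/2$ in place of $\varepsilon$.

Finally, the newforms of $X_0(N)$ correspond to the cuspidal representations of
$\GL_2$ over $\F_q(T)$ with trivial central character and conductor
$N\cdot\infty$ which are Steinberg at $\infty$. By \ref{cor1} b), for $q$ large
in terms of $d$ and $\varepsilon$,
$$
s_q(N,d)\le q^{\varepsilon(\deg N+2)}.
$$
The genus of $X_0(N)$ is $(q^{\deg N}-q)/(q^2-1)$ if $\deg N$ is odd, and
$(q^{\deg N}-q^2)/(q^2-1)$ if it is even (see \cite{Ge}). For $\deg N\ge3$ this
gives
$$
s_q(N)\ge q^{\deg N-2}\ge q^{(\deg N+2)/5}.
$$
Taking $\varepsilon=\alpha/5$ we obtain \ref{cor2}.

\begin{remark}
The exponential dependence on $b$ in \ref{th1} cannot be improved. If $p$ is odd
and $X$ is the projective line minus $s\ge1$ rational points, the quadratic
characters give $L_1(X,1)\ge2^{s-1}$. We do not know whether the term $\log q$
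is needed.
\end{remark}

\begin{remark}
Tameness cannot be dropped in small characteristic. For $p=2$ the covers
$y^2+y=P(T)$, with $\deg P\le2a$, give $q^a$ inequivalent characters on the
affine line. They have rational traces and conductor of degree at most $2a$.
\end{remark}

\section{Small primes of the trace field}

The factor $3^{nd}$ in \ref{th1} appears because the prime $\ell$ may be inert in
the trace field. Here we replace it by a prime of degree one. We put
$$
\Lambda=d\log(2qb)\ge2,
$$
and $C_1,C_2,\dots$ are constants which depend only on $n$.

\subsection{The discriminant}

\begin{lemma}\label{disc}
If $V$ is a tame sheaf of degree at most $d$, then
$\log|\disc E(V)|\le C_1\Lambda^2$.
\end{lemma}

\begin{proof}
Let $m$ be the least positive multiple of $n$ with $q^m>4r^2$, and let $j=j(V)$.
We claim that $E(V)$ is generated by the values of $t_V$ on $X(\F_{q^m})$ and
$X(\F_{q^{m+j}})$.

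Let $\sigma\in\Gal(\Qb/\Q)$ fix these values. By \ref{laf} c) and \ref{comp} a)
there is a tame sheaf $V'$ with $t_{V'}=\sigma\circ t_V$. By \ref{orth} b),
$$
\langle V,V'\rangle_m=\langle V,V\rangle_m\ge q^m-rq^{m/2}>rq^{m/2}.
$$
So $V'\cong V\otimes\alpha^{\deg}$ for some $\alpha$, by \ref{orth} a). Again by
\ref{orth} b), $t_V$ does not vanish identically on either of the two sets.
Therefore $\alpha^m=\alpha^{m+j}=1$. It follows that $\alpha^j=1$ and
$V'\cong V$. Thus $\sigma$ fixes $E(V)$, and the claim is proved.

By \ref{laf} b), the field $E(V)$ is then generated by algebraic integers whose
conjugates are bounded by $H=nq^{n(m+n)}$. Since $q^m\le4q^nr^2$, we have
$\log H\le C_2\log(2qb)$. Some monomials of degree less than $d$ in these
generators form a basis of $E(V)$ over $\Q$. Hadamard's inequality gives
$|\disc E(V)|\le d^dH^{2d^2}$.
\end{proof}

\subsection{Proof of Theorem \ref{th2}}

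Let $E$ be the trace field of a tame sheaf of degree at most $d$. Under the
Riemann hypothesis for $E$, the number of prime ideals of norm at most $y$ is
$$
\mathrm{Li}(y)+O\bigl(\sqrt y\,(\log|\disc E|+d\log y)\bigr),
$$
with an absolute implied constant (\cite{Se1}, Th\'eor\`eme 4). At most
$d\sqrt y$ of them have residue degree greater than $1$. At most
$d(1+\log|\disc E|)$ of them divide $p\cdot\disc E$. By \ref{disc}, for
$y=\Lambda^{C_3}$ with $C_3$ large, some prime ideal remains. So there are a
prime $\ell\le y$, different from $p$, and an embedding $E\to\Q_\ell$.

Fix $\ell\le y$ and consider the sheaves for which such an embedding exists. By
\ref{comp} b) they satisfy the hypothesis of \ref{key} with
$$
\kappa=d,\qquad e=1,\qquad f=n.
$$
Now $B=d\ell^n\le\Lambda^{C_4}$, and both $d$ and $du$ are at most $\Lambda$.
Hence (\ref{ineq}) fails for $\tau=\lceil\Lambda^{C_5}\rceil$, if $C_5$ is large.
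So these sheaves lie in fewer than $(24B\tau)^r\le\Lambda^{C_6b}$ equivalence
classes. Summing over $\ell\le\Lambda^{C_3}$ we obtain \ref{th2}.

\section{Modular forms}

We fix $k$ and $d$, and the constants are allowed to depend on them. In this
section $\ell=2$, and $p$ denotes a rational prime. A number field is
\emph{unramified outside} $2N$ if it is unramified at all the finite primes not
dividing $2N$.

\subsection{Forms with a given residual field}

Let $f=\sum a_n(f)e^{2\pi inz}$ be a newform of level $N$ with $[K_f:\Q]\le d$.
For each embedding $\sigma:K_f\to\Qb_2$, Deligne's theorem (see \cite{DS},
Th\'eor\`eme 6.1) gives a representation
$$
\rho_{f,\sigma}:\Gal(\Qb/\Q)\to\GL_2(O),
$$
where $O$ is the ring of integers of the closure of $\sigma(K_f)$. This ring has
type $(d,d)$. The representation is unramified outside $2N$, and the trace of
$\mathrm{Frob}_p$ is $\sigma(a_p(f))$ for $p\nmid2N$.

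Let $L_f$ be the compositum of the fields cut out by the semisimplified
reductions of all the $\rho_{f,\sigma}$. It is Galois over $\Q$ and unramified
outside $2N$, and its degree is at most $2^{4d^2}$. The image of $\Gal(\Qb/L_f)$
under each $\rho_{f,\sigma}$ is a pro-$2$ group.

For a number field $L$ unramified outside $2N$, let $2^{a(L)}-1$ be the number
of its quadratic extensions unramified outside $2N$. Let $\widetilde L$ be its
maximal pro-$2$ extension unramified outside $2N$. By Burnside's basis theorem
$\Gal(\widetilde L/L)$ has $a(L)$ generators. So if $L=L_f$, then all the
$\rho_{f,\sigma}$ factor through
$$
\Gamma_L=\Gal(\widetilde L/\Q),
$$
and this group has $a(L)+4d^2$ generators.

\begin{proposition}\label{mod}
There is a constant $C$ such that, for every integer $b\ge a(L)+4d^2$, the
number of newforms $f$ of level $N$ with $[K_f:\Q]\le d$ and $L_f=L$ is at most
$$
\Bigl(C\Bigl(1+\frac{\log N}b\Bigr)\Bigr)^{4b}.
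$$
\end{proposition}

\begin{proof}
Put $r=4b$ and $M=(24\cdot2^d\tau)^r$, and suppose that $f_1,\dots,f_M$ are
different forms of this kind. The series
$$
f_i^\circ=\sum_{(n,2N)=1}a_n(f_i)e^{2\pi inz}
$$
are cusp forms of weight $k$ on $\Gamma_0(4N^2)$ (\cite{Mi}, Lemma 4.6.5). They
are non-zero eigenvectors of the operators $T_p$ for $p\nmid2N$. By strong
multiplicity one their systems of eigenvalues are different, so they are
linearly independent.

The index of $\Gamma_0(4N^2)$ in $\mathrm{SL}_2(\Z)$ is at most $16N^4$. By the
valence formula, a form on this group is determined by its coefficients of index
at most $Y=2kN^4$. Hence there are $n_1,\dots,n_M\le Y$, prime to $2N$, such
that the matrix
$$
A=(a_{n_j}(f_i))
$$
is invertible. Its entries are algebraic integers. By Deligne's bound all their
conjugates have absolute value at most $2Y^{k/2}\le H=Y^k$.

By the Hecke relations, $a_{n_j}(f)$ is a polynomial in the $a_p(f)$ with
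$p\,|\,n_j$. This polynomial has integer coefficients and depends only on $n_j$
and $k$. So it defines a trace polynomial $\Phi_j$ of $\Gamma_L$, and every
embedding is good for every row, with rings of type $(d,d)$. Proposition
\ref{global}, with $\kappa=1$, gives
$$
\tau\le d\log(24\cdot2^d\tau)+\frac{dk\log(2kN^4)}{2b}.
$$
This is false for $\tau=\lceil C'(1+(\log N)/b)\rceil$ with $C'$ large, and the
proposition follows.
\end{proof}

\begin{corollary}\label{eta}
Given $\varepsilon>0$ there is $0<\eta\le\varepsilon$ with the following
property. If $N$ is large and $a(L)\le\eta\log N$, then at most
$N^{\varepsilon/2}$ newforms of level $N$ have $[K_f:\Q]\le d$ and $L_f=L$.
\end{corollary}

\begin{proof}
Take $b=\lceil\eta\log N\rceil+4d^2$, which is at most $2\eta\log N$ for large
$N$. The bound of \ref{mod} is then at most $N^\theta$, where
$\theta=8\eta\log(C(1+1/\eta))$. This exponent tends to $0$ with $\eta$.
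\end{proof}

\subsection{Proof of Theorem \ref{th3}}

Let $\eta$ be as in \ref{eta}, and put $D=2^{4d^2+1}$ and $\delta=\eta/2$.
Assume $\nu_D(N)\le N^\delta$. Then there are at most $N^\delta$ possible fields
$L_f$. Each of them has at most $N^\delta$ quadratic extensions unramified
outside $2N$, so $a(L_f)\le\eta\log N$ for large $N$. By \ref{eta},
$$
s(N,d)\le N^{\delta}N^{\varepsilon/2}\le N^\varepsilon.
$$

The discriminant of a field of degree at most $D$ unramified outside $2N$
divides $(2N)^c$, for some $c=c(D)$. This number has $N^{o(1)}$ divisors. So the
discriminant multiplicity conjecture implies $\nu_D(N)=N^{o(1)}$, which gives
the last assertion.

\subsection{Proof of Theorem \ref{th4}}

Now $d=1$, and the reductions take values in $\GL_2(\F_2)=S_3$. Hence $L_f$ is
either $\Q$ or the Galois closure of a cubic field $F$. We write $\omega$ for
the number of prime factors of $2N$, so that $\omega=o(\log N)$.

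\begin{lemma}\label{cubic}
If $L_f=\Q$, then $a(L_f)=O(\omega)$. Otherwise $\disc F$ divides $8N$, and
$$
a(L_f)\le2\log\#\Cl(F)[2]+O(\omega).
$$
\end{lemma}

\begin{proof}
The conductor of the $2$-adic representation of $f$ agrees with $N$ at the odd
primes \cite{Ca}, and reduction can only lower it. Every subgroup of $S_3$ has
invariants of the same dimension in the standard representation over $\F_2$ and
in the standard representation over $\mathbb C$. So these two representations
have the same conductor at the odd primes. The conductor of the second one is
$|\disc F|$. The exponent of $2$ in the discriminant of a cubic field is at most
$3$. Therefore $\disc F$ divides $8N$.

For a field $K$ of degree at most $3$ unramified outside $2N$, Kummer theory
gives
$$
a(K)\le\log\#\Cl(K)[2]+O(\omega).
$$
If $K$ has degree at most $2$, this is $O(\omega)$ by genus theory. It remains
to treat the case in which $L_f$ has group $S_3$. Let $K_2$ be its quadratic
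subfield, and let $G$ be the Galois group of the maximal extension of $\Q$
unramified outside $2N$. By Shapiro's lemma, for each subfield $K$ of $L_f$, the
number $a(K)$ is the dimension of $H^1(G,P_K)$, where $P_K$ is the permutation
module over $\F_2$ on the embeddings of $K$. If $U$ is the standard module, then
$$
P_{L_f}\cong P_{K_2}\oplus U\oplus U,\qquad P_F\cong\F_2\oplus U.
$$
Hence $a(L_f)\le a(K_2)+2a(F)$.
\end{proof}

Put
$$
c(N)=\sum_{\disc F\,|\,8N}\#\Cl(F)[2],
$$
where $F$ runs over the cubic fields. Then
$$
\sum_{N\le x}c(N)\le8x\sum_{|\disc F|\le8x}\frac{\#\Cl(F)[2]}{|\disc F|}.
$$
By the theorems of Davenport--Heilbronn \cite{DH} and Bhargava (\cite{Bh},
Theorem 5), the sum of $\#\Cl(F)[2]$ over the non-cyclic cubic fields with
$|\disc F|\le y$ is $O(y)$. So these fields contribute $O(\log x)$ to the last
sum. There are $m^{o(1)}$ cyclic cubic fields of discriminant $m^2$, and their
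class numbers are at most $m^{1+o(1)}$. So the cyclic fields contribute
$x^{o(1)}$. Altogether
$$
\sum_{N\le x}c(N)\le x^{1+o(1)}.
$$

Let $\eta$ be as in \ref{eta}. Apart from at most
$x^{1/2}+x^{1-\eta/6+o(1)}$ exceptions, the levels $N\le x$ satisfy
$$
N\ge x^{1/2}\qquad\text{and}\qquad c(N)\le x^{\eta/6}\le N^{\eta/3}.
$$
Take such a level, with $x$ large. By \ref{cubic} there are at most
$1+N^{\eta/3}\le N^{\varepsilon/2}$ possible fields $L_f$, and each of them has
$a(L_f)\le\eta\log N$. By \ref{eta} we get $s(N,1)\le N^\varepsilon$. This is
the first assertion of \ref{th4}.

For the second one, take $\varepsilon=1/2$. The levels that we have kept
contribute at most $x^{3/2}$ forms. Each of the $O(x^{1-\delta})$ exceptional
levels contributes at most $\dim S_k(\Gamma_0(N))=O(x\log x)$. The proof of
\ref{th4} is complete.

\end{document}
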